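\documentclass[11pt]{amsart}

\usepackage{amsfonts}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\theoremstyle{remark}
\newtheorem{eg}[thm]{Example}
\newtheorem{rmk}[thm]{Remark}

\numberwithin{equation}{section}

\def\A{{\mathbb A}}
\def\C{{\mathbb C}}
\def\P{{\mathbb P}}
\def\O{\mathcal{O}}
\def\D{\mathcal{D}}
\def\H{\mathcal{H}}
\def\J{\mathcal{J}}
\def\bb{\mathfrak{b}}
\def\cc{\mathfrak{c}}
\def\mm{\mathfrak{m}}
\def\me{\widetilde{\alpha}}

\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\lc}{lc}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Pf}{Pf}

\begin{document}

\title[Minimal exponents and birational rigidity]
{Bounds for minimal exponents and the birational rigidity
of singular hypersurfaces}
\author{Claude}
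\date{Autonomous unpublished manuscript}


\maketitle

\section*{Introduction}

Let $X$ be a hypersurface in a smooth complex algebraic variety $Y$.
The minimal exponent $\me_x(X)$ of $X$ at a point $x$, introduced by
Saito in \cite{Sa}, is defined in terms of the Bernstein--Sato
polynomial of a local equation. It is infinite at smooth points, it is
larger than $1$ precisely at rational singularities, and it equals
$\dim Y/\nu$ at an ordinary singular point of multiplicity $\nu$. We
write $\me(X)$ for its least value on $X$. The purpose of this paper is
to show that this local invariant controls the birational geometry of
Fano hypersurfaces of index one. A lower bound by an absolute constant
implies birational superrigidity, with no further assumption on the
singular locus.

The connection comes from two results comparing $\me(X)$ with the log
canonical thresholds $\lc(Y,V)$ and $\lc(X,V)$ of a subscheme
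$V\subset X$. The inequality $\me_x(X)\leq\lc_x(Y,V)$ fails in general
(compare \cite{Mu2}, Remark~3.7). In the first section we show that
when it fails, $X$ behaves like a general hypersurface containing $V$:
passing from $Y$ to $X$ lowers the threshold by no more than one.

\begin{thm}\label{intro1}
If $X$ has rational singularities and $V\subset X$ is a nowhere dense
closed subscheme, then for every $x\in V$ we have
$$
\lc_x(X,V)\geq\min\{\me_x(X),\,\lc_x(Y,V)\}-1.
$$
\end{thm}

The proof combines a formula of Musta\c{t}\u{a} \cite{Mu1}, which
expresses the log canonical threshold of an ideal as a minimal exponent,
with a homogeneity argument for $\D$-modules.

In the second section we turn to projective hypersurfaces. We prove
that if $V$ is cut out in degree lower than that of $X$, then a bound
for $\lc(Y,V)$ along a large enough subvariety forces the same bound
for $\me(X)$. Let $X_\lambda$ denote the closed set of points
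$x\in X$ with $\me_x(X)\leq\lambda$, and put $\dim\emptyset=-1$.

\begin{thm}\label{intro2}
Let $V\subset\P^N$ be a subscheme of codimension at least two, defined
by forms $g_1,\dots,g_r$ of degree $d-1$, and let $X$ be a hypersurface
of degree $d$ whose equation lies in the ideal $(g_1,\dots,g_r)$. If
$W\subseteq V$ is a closed subvariety such that
$\lc_x(\P^N,V)\leq\lambda$ for every $x\in W$, then
$$
\dim W\leq\dim(W\cap X_\lambda)+\lfloor\lambda\rfloor.
$$
\end{thm}

This bound is sharp. When $V$ is a linear space and $X$ is smooth, it
is the classical inequality $2\dim V\leq\dim X$. In the third section
we apply the two theorems to the multiplier ideals of a movable linear
system, and deduce that the worst singularities of such a system are
confined to a set of small dimension.

The last section concerns hypersurfaces of degree $N$ in $\P^N$. The
smooth ones are birationally superrigid for every $N\geq4$. This is due
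to Iskovskikh and Manin \cite{IM} for $N=4$. After work of Pukhlikov,
Cheltsov, and de Fernex, Ein and Musta\c{t}\u{a} \cite{dFEM}, who
reached $N\leq12$, it was proved in general by de Fernex \cite{dF1};
see \cite{Ko2} for the history. For singular hypersurfaces the
statement can fail, and the problem is to decide which singularities
may be allowed. Pukhlikov \cite{Pu2} and Eckl and Pukhlikov \cite{EP}
treated, respectively, ordinary multiple points and quadratic
singularities of rank at least five, under genericity conditions on the
equation. The criteria of de Fernex \cite{dF2} and of Liu and Zhuang
\cite{LZ} need no genericity, but they are designed for singular loci
of small dimension. Our main result is the following.

\begin{thm}\label{intro3}
Let $X\subset\P^N$ be a hypersurface of degree $N$, with $N\geq40$. If
$\me(X)>5/2$, then $X$ is a birationally superrigid Fano variety. In
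particular, $X$ is not rational.
\end{thm}

The hypothesis allows singular loci of codimension five in $X$, and
points of any multiplicity below $2N/5$. It holds for all hypersurfaces
with $2$-Du Bois singularities, and for general Pfaffian hypersurfaces.
Worse singularities can be allowed along a small subset. For instance,
isolated singularities of any type are admissible as soon as $N\geq54$
and $\me(X)>N/(N-32)$ (see Theorem~\ref{main} for the precise
statement).

There is little room to lower the constant $5/2$: a general
determinantal hypersurface of degree $N$ in $\P^N$ has minimal exponent
$2$, and it is rational. We do not know whether the condition
$\me(X)>2$ is sufficient, and we do not treat the case $N<40$.

The idea of applying Nadel vanishing to a multiple of the movable
system beyond its threshold comes from the work of de Fernex \cite{dF1}
and Zhuang \cite{Zh}, and our final estimate uses the lower bound for
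log canonical thresholds in \cite{dFEM}. In those papers the singular
loci of movable systems are controlled by Pukhlikov's multiplicity
bound, which only applies to subvarieties that avoid $\Sing X$. Here
that bound is needed only for centers of codimension two. For all other
centers it is replaced by Theorems~\ref{intro1} and~\ref{intro2}.

\section{Log canonical thresholds on singular hypersurfaces}

We work over $\C$, and we refer to \cite{Ko1} for singularities of
pairs. If $E$ is a prime divisor over a normal Gorenstein variety $X$,
then $A_X(E)$ is its log discrepancy, that is, its discrepancy plus
one. Centers of divisors are closed subsets. When $X$ has canonical
singularities and $V\subset X$ is a nowhere dense closed subscheme, we
have
$$
\lc_x(X,V)=\min_E\frac{A_X(E)}{\ord_E(V)},
$$
where $E$ runs over the divisors whose center contains $x$. The minimum
of $\lc_x(X,V)$ over all $x$ is denoted by $\lc(X,V)$.

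Let $f$ be a nonzero regular function on a smooth variety $Y$. The
Bernstein--Sato polynomial $b_{f,x}$ is the monic generator of the
ideal of those $b\in\C[s]$ for which
$$
b(s)f^s\in\D_Y[s]f^{s+1}
$$
holds near $x$. Its roots are negative rational numbers \cite{Ka}. If
$f(x)=0$, then $s+1$ divides $b_{f,x}$, and the {\it minimal exponent}
$\me_x(f)$ is the negative of the largest root of $b_{f,x}(s)/(s+1)$.
We put $\me_x(f)=\infty$ if there is no such root, or if $f(x)\neq0$.
The minimal exponent depends only on the hypersurface defined by $f$,
and it is preserved by smooth pull-back. As a function of $x$ it takes
finitely many values, and the sets $\{x\mid\me_x(f)\leq\lambda\}$ are
closed. We collect the other known facts that we need.

\begin{prop}\label{known}
Let $X\subset Y$ be a hypersurface, and let $x\in X$.
\begin{enumerate}
\item[(i)] $X$ has rational singularities at $x$ if and only if
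$\me_x(X)>1$.
\item[(ii)] If $Y'\subseteq Y$ is a smooth subvariety through $x$, not
contained in $X$, then $\me_x(X\cap Y')\leq\me_x(X)$.
\item[(iii)] If $X$ has multiplicity $\nu\geq2$ at $x$, and if the
singular locus of its projectivized tangent cone has dimension
$\tau\geq-1$, then
$$
(\dim Y-\tau-1)/\nu\leq\me_x(X)\leq\dim Y/\nu.
$$
\item[(iv)] If $X$ is reduced and $H$ is a general member of a base
point free linear system on $Y$, then $X\cap H$ is reduced, and
$\me_p(X\cap H)=\me_p(X)$ for every $p\in X\cap H$.
\item[(v)] If $g_1,\dots,g_r\in\O(Y)$ define a proper subscheme
$V\subset Y$, and if $G=\sum_iy_ig_i\in\O(Y\times\A^r)$, then
$\me_{(p,0)}(G)=\lc_p(Y,V)$ for every $p\in Y$.
\end{enumerate}
\end{prop}

\begin{proof}
Assertion (i) is \cite{Sa}, Theorem~0.4, while (ii) and (iii) are part
of \cite{MP2}, Theorem~E. For (iv), recall that the minimal exponent of
a reduced divisor detects the triviality of its Hodge ideals
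(\cite{MP2}, Corollary~C), and that these ideals commute with
restriction to a general $H$ (\cite{MP1}, Theorem~13.1). One applies
this to each of the finitely many finite values of $\me_p(X)$, and uses
Bertini's theorem at the smooth points. Assertion (v) is \cite{Mu1},
Corollary~1.2, applied to a small neighborhood of $p$. Note that the
sets $\{\me(G)\leq\lambda\}$ are closed and stable under rescaling $y$,
so the least value of $\me(G)$ is attained where $y=0$.
\end{proof}

A hypersurface with rational singularities is normal, Gorenstein and
canonical. In particular, its log discrepancies are positive integers.
The next statement is a more precise form of Theorem~\ref{intro1}.

\begin{thm}\label{adjunction}
Let $X\subset Y$ be a hypersurface, let $V$ be a closed subscheme of
$X$, and let $x\in V$. If $\beta>0$ is a rational number such that
$$
\me_x(X)\geq1+\beta\quad\text{and}\quad\lc_x(Y,V)\geq1+\beta,
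$$
then $(Y,X+\beta\cdot V)$ is log canonical at $x$. In particular,
$\lc_x(X,V)\geq\beta$.
\end{thm}

\begin{eg}
Let $X\subset\A^n$ be the cone over a smooth hypersurface of degree
$d$, with $2\leq d<n$, so that $\me_0(X)=n/d$. Let $V_t$ be defined by
$\mm_0^t$, with $t\leq d$. Then $\lc_0(\A^n,V_t)=n/t$ and
$\lc_0(X,V_t)=(n-d)/t$. For $t=d$ we have equality in
Theorem~\ref{intro1}. For $t<d$ the threshold drops by more than one,
so the minimal exponent cannot be omitted from the statement.
\end{eg}

The proof relies on the following lemma, which is a relative version of
the classical Euler operator argument for quasi-homogeneous isolated
singularities.

\begin{lem}\label{euler}
Let $T$ be a smooth variety, and let $G\in\O(T)[t_1,\dots,t_r]$ be
nonzero and weighted homogeneous of degree $1$, where $t_i$ has
rational weight $w_i>0$. If $p\in T$ is such that
$$
\gamma:=\me_{(p,0)}(G)<w_1+\dots+w_r,
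$$
then there is $t\in\A^r\setminus\{0\}$ with $\me_{(p,t)}(G)\leq\gamma$.
\end{lem}

\begin{proof}
Suppose that there is no such $t$. The closed set
$Z=\{\me(G)\leq\gamma\}$ is invariant under the weighted action of
$\C^*$ on $T\times\A^r$. Since weighted projective spaces are complete,
the image of $Z\setminus(T\times\{0\})$ in $T$ is closed, and by
assumption it does not contain $p$. After shrinking $T$, we may
therefore assume that $T$ is affine and $Z\subseteq T\times\{0\}$.

Let $b$ be the Bernstein--Sato polynomial of $G$ on $T\times\A^r$,
which is the least common multiple of the local ones. Then $-\gamma$ is
a root of $b(s)/(s+1)$. Consider the class
$$
\xi=\Big[\frac{b(s)}{s+\gamma}\,G^s\Big]\in\D[s]G^s/\D[s]G^{s+1}.
$$
By the definition of $b$, we have $\xi\neq0$ and $s\xi=-\gamma\xi$. At
a point outside $Z$ the minimal exponent is larger than $\gamma$, so
the local Bernstein--Sato polynomial divides $b(s)/(s+\gamma)$. Hence
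$\xi$ vanishes outside $T\times\{0\}$, and it is killed by a power of
the ideal $(t_1,\dots,t_r)$. We can thus find a monomial $t^u$ such
that $\eta=t^u\xi$ is nonzero and $t_i\eta=0$ for every $i$.

Let $\theta=\sum_iw_it_i\partial_{t_i}$. Since $\theta G=G$, we have
$\theta\xi=s\xi=-\gamma\xi$, and so
$$
\theta\eta=\Big(\sum_iw_iu_i-\gamma\Big)\eta.
$$
On the other hand $\theta=\sum_iw_i(\partial_{t_i}t_i-1)$, which gives
$\theta\eta=-(\sum_iw_i)\eta$. It follows that
$\gamma=\sum_iw_i(u_i+1)\geq\sum_iw_i$, contrary to the hypothesis.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{adjunction}]
We may assume that $Y$ is affine, that $X$ is defined by $f$, and that
$V$ is defined by the ideal $\bb=(g_1,\dots,g_r)$, which contains $f$.
Write $\beta=j/k$, with $j$ and $k$ positive integers. On
$Y\times\A^j$, with coordinates $z_1,\dots,z_j$ on the second factor,
consider the ideal
$$
\cc=(f)+(z_1,\dots,z_j)^k\cdot\bb.
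$$
Let $\gamma$ be its log canonical threshold at $(x,0)$. We claim that
\begin{equation}\label{claim}
\gamma\geq1+\beta.
\end{equation}

Introduce new variables $y_0$ and $y'=(y_{u,i})$, where $z^u$ runs over
the monomials of degree $k$ and $1\leq i\leq r$, and put
$$
G=y_0f+\sum_{u,i}y_{u,i}z^ug_i.
$$
By Proposition~\ref{known}(v), $\gamma$ is the minimal exponent of $G$
at the point over $x$ where $y_0$, $y'$ and $z$ vanish. We regard $G$
as a polynomial in $(y_0,z)$, whose coefficients are functions on the
product of $Y$ with the space of the $y'$. It is weighted homogeneous
of degree $1$ if $y_0$ has weight $1$ and each $z_l$ has weight $1/k$.
The sum of these weights is $1+\beta$.

If \eqref{claim} fails, then Lemma~\ref{euler} provides
$(c,\zeta)\neq(0,0)$ such that $G$ has minimal exponent at most
$\gamma$ at the point over $x$ given by
$$
y'=0,\qquad y_0=c,\qquad z=\zeta.
$$
Suppose that $c\neq0$. The restriction of $G$ to the copy of $Y$
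through this point is $cf$, so $\me_x(X)\leq\gamma$ by
Proposition~\ref{known}(ii). Suppose instead that $c=0$, so that
$\zeta\neq0$. The restriction of $G$ to $\{z=\zeta\}$ is
$y_0f+\sum y_{u,i}\zeta^ug_i$, and its coefficients generate $\bb$.
Parts (ii) and (v) of Proposition~\ref{known} then give
$\lc_x(Y,V)\leq\gamma$. Both conclusions contradict our assumptions,
which proves \eqref{claim}.

Now let $E$ be a prime divisor on a smooth birational model $Y'$ of
$Y$, whose center contains $x$. Put $p=\ord_E(f)$ and $q=\ord_E(\bb)$,
and note that $p\geq q$. Consider the monomial valuation on
$Y'\times\A^j$ which gives weight $1$ to $E\times\A^j$ and weight
$(p-q)/k$ to each $z_l$. Its center on $Y\times\A^j$ contains $(x,0)$,
its value on $\cc$ is $p$, and its log discrepancy is
$A_Y(E)+\beta(p-q)$. We deduce from \eqref{claim} that
$A_Y(E)+\beta(p-q)\geq(1+\beta)p$, that is,
$$
A_Y(E)\geq\ord_E(f)+\beta\ord_E(\bb).
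$$
Therefore $(Y,X+\beta\cdot V)$ is log canonical at $x$. The last
assertion follows by adjunction.
\end{proof}

We will use the theorem to obtain upper bounds for thresholds on the
ambient variety.

\begin{cor}\label{upper}
Let $X\subset Y$ be a hypersurface with rational singularities, and let
$E$ be a divisor over $X$, with log discrepancy $A=A_X(E)$. Let
$V\subset X$ be a nowhere dense closed subscheme with
$\ord_E(V)\geq e>0$. If $x$ is a point in the center of $E$, and if
$\me_x(X)>1+\varepsilon$ for some $\varepsilon>0$, then
$$
\lc_x(Y,V)\leq\Big\lceil\frac{A}{\varepsilon e}\Big\rceil+\frac Ae.
$$
\end{cor}

\begin{proof}
Let $f$ and $\bb$ be as above, put $t=\lceil A/(\varepsilon e)\rceil$,
and let $V_t\subset X$ be defined by $(f)+\bb^t$. We have
$$
\lc_x(X,V_t)\leq\frac A{te}\leq\varepsilon<\me_x(X)-1,
$$
so Theorem~\ref{intro1} gives $\lc_x(Y,V_t)\leq1+A/(te)$. The ideal of
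$V_t$ contains $\bb^t$, hence $\lc_x(Y,V)\leq t\cdot\lc_x(Y,V_t)$.
\end{proof}

\section{Hypersurfaces containing a subscheme defined in lower degree}

In this section we prove Theorem~\ref{intro2}. The following example
shows that the bound is optimal, and it is the model for the argument.

\begin{eg}
Let $V=W\subset\P^N$ be the linear space $x_1=\dots=x_c=0$, where
$c\geq2$, so that $\lc(\P^N,V)=c$. A hypersurface $X$ of degree
$d\geq2$ containing $V$ has an equation $\sum_ih_ix_i$, and it is
singular at the common zeros of $h_1,\dots,h_c$ on $V$. If the $h_i$
are general and $\dim V\geq c$, then these zeros form a set of
codimension $c$ in $V$. Along this set $X$ has quadratic singularities
of rank $2c$, whose minimal exponent is $c$.
\end{eg}

For an arbitrary $V$, the number of generators can be much larger than
$\dim W$, and we cannot make all the coefficients $h_i$ vanish. The
next lemma says that $\lfloor\lambda\rfloor$ conditions on their values
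are enough.

\begin{lem}\label{cone}
Let $Y$ be a smooth variety, let $g_1,\dots,g_r\in\O(Y)$ define a
subscheme $V$ of codimension at least two, and put $G=\sum_iy_ig_i$. If
$\lc_x(Y,V)\leq\lambda$, then the closed cone
$$
Z_x=\{y\in\A^r\mid\me_{(x,y)}(G)\leq\lambda\}
$$
contains the origin, and $\dim Z_x\geq r-\lfloor\lambda\rfloor$.
\end{lem}

\begin{proof}
The first assertion is Proposition~\ref{known}(v). Put
$j=\lfloor\lambda\rfloor+1$, and suppose that $\dim Z_x\leq r-j$. In
particular, $j\leq r$. Let $L\subseteq\A^r$ be the intersection of
$r-j$ general hyperplanes through the origin, and let $G_L$ be the
restriction of $G$ to $Y\times L$. Then $L\cap Z_x=\{0\}$.

The hypersurface defined by $G$ is smooth outside $V\times\A^r$, hence
it is reduced. The linear forms in $y$ have no common zero on
$Y\times(\A^r\setminus\{0\})$, so Proposition~\ref{known}(iv) gives
\begin{equation}\label{bertini}
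\me_{(x,y)}(G_L)=\me_{(x,y)}(G)\quad
\text{for every }y\in L\setminus\{0\}.
\end{equation}
At the origin, Proposition~\ref{known}(ii) gives
$$
\me_{(x,0)}(G_L)\leq\me_{(x,0)}(G)\leq\lambda<j.
$$
We apply Lemma~\ref{euler} to $G_L$, giving weight $1$ to each of the
$j$ coordinates on $L$. This produces $y\in L\setminus\{0\}$ with
$\me_{(x,y)}(G_L)\leq\lambda$. By \eqref{bertini} we have $y\in Z_x$, a
contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{intro2}]
We may assume that $\dim W\geq\lfloor\lambda\rfloor$. Write the
equation of $X$ as $F=\sum_i\ell_ig_i$, where the $\ell_i$ are linear
forms. Let $Y=\A^{N+1}\setminus\{0\}$, and let $\widehat W\subset Y$ be
the inverse image of $W$. Since $Y\to\P^N$ is smooth, we can compute
minimal exponents and log canonical thresholds on $Y$.

Put $G=\sum_iy_ig_i$, and consider the closed subset
$$
Z=\{(x,y)\in\widehat W\times\A^r\mid\me_{(x,y)}(G)\leq\lambda\}
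$$
of $Y\times\A^r$. By Lemma~\ref{cone}, it has an irreducible component
$Z'$ with
$$
\dim Z'\geq\dim W+1+r-\lfloor\lambda\rfloor.
$$
As $G$ is homogeneous, the closure $\overline{Z'}$ in
$\A^{N+1}\times\A^r$ is a cone. Its intersection with the linear
subspace
$$
\Gamma=\{y_1=\ell_1(x),\dots,y_r=\ell_r(x)\}
$$
therefore has dimension at least
$\dim W+1-\lfloor\lambda\rfloor\geq1$.

A nonzero point $(x,y)$ of $\overline{Z'}\cap\Gamma$ has $x\neq0$, so
it lies in $Z$. The first projection identifies $\Gamma$ with
$\A^{N+1}$, and $G|_\Gamma$ with $F$. Proposition~\ref{known}(ii) gives
$$
\me_x(F)\leq\me_{(x,y)}(G)\leq\lambda.
$$
Thus $\overline{Z'}\cap\Gamma$ embeds in the affine cone over
$W\cap X_\lambda$, and the theorem follows.
\end{proof}

\section{Singularities of movable linear systems}

Throughout this section, $X\subset\P^N$ is a hypersurface of degree
$N\geq4$ with rational singularities. Thus $X$ is irreducible and
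canonical, and $\omega_X\simeq\O_X(-1)$. Let $\H\subseteq|\O_X(m)|$,
with $m\geq1$, be a linear system whose base scheme $B$ has codimension
at least two in $X$. For a divisor $E$ over $X$, we write
$$
A(E)=A_X(E)\quad\text{and}\quad\mu(E)=\ord_E(B)/m.
$$
The pair $(X,\frac1m\cdot B)$ is canonical if and only if
$\mu(E)\leq A(E)-1$ for every $E$. Our aim is the following bound.

\begin{thm}\label{centers}
Let $E$ be a divisor over $X$, with center $W$, such that
$2\mu(E)>A(E)$. If
$$
\lambda\geq1+\frac{A(E)}{\lceil2\mu(E)\rceil-A(E)},
$$
then $\dim W\leq\dim X_\lambda+\lfloor\lambda\rfloor$.
\end{thm}

For a rational number $c$ with $0<c<2$, let $\J_c\subseteq\O_X$ be the
multiplier ideal of $(X,\frac cm\cdot B)$. Recall that if
$\pi:X'\to X$ is a log resolution and $B'$ is the divisor
$\pi^{-1}(B)$, then
$$
\J_c=\pi_*\O_{X'}\big(K_{X'/X}-\lfloor\tfrac cmB'\rfloor\big).
$$
Let $\Sigma_c\subset X$ be the subscheme defined by $\J_c$. Its support
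is the union of the centers of the divisors $E$ with
$c\mu(E)\geq A(E)$. It is contained in the support of $B$, so
$\dim\Sigma_c\leq N-3$. Moreover, for every divisor $E$ over $X$ we
have
\begin{equation}\label{order}
\ord_E(\Sigma_c)\geq\lfloor c\mu(E)\rfloor-A(E)+1.
\end{equation}

We can apply Theorem~\ref{intro2} to $\Sigma_c$ because of the next
proposition.

\begin{prop}\label{regularity}
If $\dim\Sigma_c\leq q$, for some integer $q\geq0$, then the ideal
sheaf $\bb$ of $\Sigma_c$ in $\P^N$ is $(q+2)$-regular. In particular,
$\Sigma_c$ is defined by forms of degree $q+2$, and these generate the
homogeneous ideal of $\Sigma_c$ in all larger degrees.
\end{prop}

\begin{proof}
Since $\omega_X\simeq\O_X(-1)$ and $c<2$, Nadel vanishing (\cite{Laz},
Section~9.4) gives $H^i(X,\J_c(k))=0$ for $i>0$ and $k\geq1$. The exact
sequence
$$
0\to\O_{\P^N}(k-N)\to\bb(k)\to\J_c(k)\to0
$$
shows that $H^i(\P^N,\bb(k))=0$ in the same range. This gives the
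vanishing of $H^i(\P^N,\bb(q+2-i))$ for $1\leq i\leq q+1$. For
$q+2\leq i\leq N$, we use instead the exact sequence
$$
H^{i-1}(\O_{\Sigma_c}(q+2-i))\to H^i(\bb(q+2-i))\to
H^i(\O_{\P^N}(q+2-i)).
$$
The first group is zero because $i-1>q$, and the last one is zero
because $q+2-i>-N-1$. The second assertion follows from Mumford's
theorem on regularity (\cite{Laz}, Theorem~1.8.3).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{centers}]
There is nothing to prove if $W\subseteq X_\lambda$, so we assume that
this is not the case. Put $e=\lceil2\mu(E)\rceil-A(E)>0$, and choose
$c<2$ so close to $2$ that
$\lfloor c\mu(E)\rfloor=\lceil2\mu(E)\rceil-1$. By \eqref{order}, we
have $\ord_E(\Sigma_c)\geq e$.

For $x\in W\setminus X_\lambda$, we apply Corollary~\ref{upper} with
$\varepsilon=\lambda-1\geq A(E)/e$, and get
$$
\lc_x(\P^N,\Sigma_c)\leq1+\frac{A(E)}e\leq\lambda.
$$
By semicontinuity, this holds at every point of $W$.

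Proposition~\ref{regularity}, with $q=N-3$, shows that $\Sigma_c$ is
defined by forms of degree $N-1$, and that the equation of $X$ lies in
the ideal generated by these forms. The conclusion now follows from
Theorem~\ref{intro2}.
\end{proof}

\begin{cor}\label{small}
Let $\sigma=\dim X_{5/2}$.
\begin{enumerate}
\item[(i)] We have $\dim\Sigma_{6/5}\leq\sigma+2$.
\item[(ii)] If $A(E)\geq3$ and $\mu(E)>A(E)-1$, then the center of $E$
has dimension at most $\sigma+2$.
\end{enumerate}
\end{cor}

\begin{proof}
Theorem~\ref{centers} applies with $\lambda=5/2$ whenever
$$
\lceil2\mu(E)\rceil-A(E)\geq\tfrac23A(E).
$$
This holds if $\frac65\mu(E)\geq A(E)$, which proves (i). Under the
assumptions in (ii), the left-hand side is at least $A(E)-1$, because
$A(E)$ is an integer, and $A(E)-1\geq\frac23A(E)$.
\end{proof}

\section{Application to birational rigidity}

A Fano variety $X$ with ${\mathbb Q}$-factorial terminal singularities
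and Picard number one is {\it birationally superrigid} if every
birational map from $X$ to the total space of a Mori fiber space is an
isomorphism. Such a variety, if of dimension at least two, is not
rational, and all its birational self-maps are automorphisms. By the
Noether--Fano inequality (see \cite{Co}, and \cite{CS}, Theorem~1.26),
$X$ is birationally superrigid provided that $(X,\frac1m\H)$ is
canonical for every linear system $\H\subseteq|-mK_X|$ without fixed
components.

We can now state the general form of our result. Theorem~\ref{intro3}
is the case $\varepsilon=3/2$ and $\sigma=-1$.

\begin{thm}\label{main}
Let $X\subset\P^N$ be a hypersurface of degree $N$. Suppose that
$\me(X)>1+\varepsilon$, where $0<\varepsilon\leq3/2$, and let
$\sigma\geq-1$ be the dimension of the set
$X_{5/2}=\{x\in X\mid\me_x(X)\leq5/2\}$. If
$$
N\geq8\Big(1+\frac1\varepsilon\Big)(\sigma+4),
$$
then $X$ is a locally factorial terminal Fano variety of Picard number
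one, and it is birationally superrigid.
\end{thm}

Before giving the proof, we list some classes of hypersurfaces to which
the theorem applies, and we discuss its hypotheses.

\begin{cor}\label{examples}
Let $X\subset\P^N$ be a hypersurface of degree $N\geq40$. Each of the
following conditions implies that $X$ is birationally superrigid.
\begin{enumerate}
\item[(i)] $X$ has $2$-Du Bois singularities.
\item[(ii)] At every singular point, the multiplicity $\nu$ and the
dimension $\tau$ of the singular locus of the projectivized tangent
cone satisfy $N-\tau-1>5\nu/2$.
\item[(iii)] $X$ is a general member of a linear system whose base
scheme $V$ has $\lc(\P^N,V)>5/2$.
\item[(iv)] $X$ is defined by the Pfaffian of a general skew-symmetric
$2N\times2N$ matrix of linear forms.
\end{enumerate}
\end{cor}

\begin{proof}
We check that $\me(X)>5/2$. Condition (i) is equivalent to
$\me(X)\geq3$, by \cite{MOPW} and \cite{JKSY}. In case (ii) we use
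Proposition~\ref{known}(iii).

In case (iii), let $g_1,\dots,g_r$ span the linear system. By
Proposition~\ref{known}(v), the function $\sum_iy_ig_i$ has minimal
exponent larger than $5/2$ at every point of
$(\A^{N+1}\setminus\{0\})\times\A^r$. We restrict it to a general line
through the origin in $\A^r$, and apply Proposition~\ref{known}(iv).

For the generic skew-symmetric matrix of size $2N$ we have the Cayley
identity
$$
\Pf(\partial)\Pf^{s+1}=(s+1)(s+3)\cdots(s+2N-1)\Pf^s
$$
(see \cite{CSS}). Hence the generic Pfaffian has minimal exponent at
least $3$, and so do its general linear sections, again by
Proposition~\ref{known}(iv). This settles (iv).
\end{proof}

\begin{rmk}\label{determinant}
Let $X\subset\P^N$ be defined by the determinant of a general
$N\times N$ matrix $M$ of linear forms, with $N\geq4$. The Cayley
identity for determinants gives $\me(X)\geq2$, and equality holds since
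$\Sing X$ has codimension four in $\P^N$. For a general
$v\in\P^{N-1}$, the $N$ linear equations $M(x)v=0$ have a unique
solution in $\P^N$. Therefore $x\mapsto\ker M(x)$ is a birational map
from $X$ to $\P^{N-1}$. It follows that the best constant in
Theorem~\ref{intro3} lies between $2$ and $5/2$. In our proof, the
value $5/2$ is needed to deal with divisors of log discrepancy $3$ in
Corollary~\ref{small}(ii).
\end{rmk}

\begin{rmk}
Suppose that $X$ has isolated singularities and $N\geq54$. Taking
$\varepsilon=32/(N-32)$ in Theorem~\ref{main}, we see that $X$ is
birationally superrigid if $\me(X)>N/(N-32)$. This is optimal up to the
value of the constant $32$. Indeed, if the only singularity of $X$ is
an ordinary point of multiplicity $N-2$, then $\me(X)=N/(N-2)$. The
projection from this point has degree two, and for a general such $X$
the corresponding birational involution is not regular. For ordinary
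singular points and large $N$, a sharper bound is proved in \cite{LZ}.
\end{rmk}

We recall the two results from the literature on smooth hypersurfaces
that enter the proof. The first is the case of divisors in Pukhlikov's
multiplicity bound.

\begin{prop}\label{pukhlikov}{\rm (\cite{Pu1}, Proposition~5)}
If $T\subset\P^4$ is a smooth hypersurface and $D\in|\O_T(m)|$, then
$D$ has only finitely many points of multiplicity larger than $m$.
\end{prop}

\begin{prop}\label{dfem}{\rm (\cite{dFEM}, Corollary~3.6)}
If $V\subset\P^N$ is a nonempty proper subscheme defined by forms of
degree $k$, then $\lc(\P^N,V)\geq\codim(V,\P^N)/k$.
\end{prop}

\begin{proof}[Proof of Theorem~\ref{main}]
Put $\rho=1+1/\varepsilon$, so that
$$
\rho\geq5/3\quad\text{and}\quad N\geq8\rho(\sigma+4)\geq40.
$$
Since $\me(X)>1$, the hypersurface $X$ has rational singularities, and
the results of the previous section apply.

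We begin with the singular locus. Suppose that $\Sing X$ has a
component of codimension $k\leq5$ in $\P^N$. A general linear subspace
of dimension $k$ meets it, and at a point $x$ of the intersection we
have $\me_x(X)\leq k/2\leq5/2$, by parts (iii) and (iv) of
Proposition~\ref{known}. Hence $X_{5/2}$ meets a general $\P^k$, and
$\sigma\geq N-5$. This contradicts our bound on $N$, so
\begin{equation}\label{sing}
\codim(\Sing X,\P^N)\geq6.
\end{equation}
By Grothendieck's theorems (\cite{Gr}, XI.3.14 and XII.3.7), $X$ is
locally factorial, and its Picard group is generated by $\O_X(1)$.

Next we estimate log discrepancies. Let $E$ be a divisor over $X$, with
center $W$, and put $k=\codim(W,\P^N)$. At a general point $x\in W$ we
have $\lc_x(\P^N,W)=k$. Corollary~\ref{upper}, with $V=W$ and $e=1$,
gives $k<1+\rho A(E)$. If $\dim W\leq\sigma+2$, we deduce
$$
A(E)>\frac{N-\sigma-3}\rho\geq8(\sigma+4)-\frac35(\sigma+3)>22.
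$$
We have shown that
\begin{equation}\label{largeA}
\dim W\leq\sigma+2\quad\Longrightarrow\quad A(E)\geq23.
\end{equation}

Suppose now that $A(E)\leq2$. By \eqref{largeA}, the center $W$ is not
contained in $X_{5/2}$. We may then apply Corollary~\ref{upper} at a
general point of $W$ with $3/2$ in place of $\varepsilon$, which gives
$k\leq\lceil4/3\rceil+2=4$. By \eqref{sing}, $X$ is smooth at the
general point of $W$, and therefore $A(E)\geq\codim(W,X)$. If $E$ is
exceptional, it follows that $A(E)=2$ and that $W$ has codimension two
in $X$. In particular, $X$ is terminal.

Assume that $X$ is not birationally superrigid. The Noether--Fano
inequality provides a linear system $\H\subseteq|\O_X(m)|$ as in the
previous section, and an exceptional divisor $E$ over $X$ with
\begin{equation}\label{NF}
\mu(E)>A(E)-1.
\end{equation}
Let $W$ be the center of $E$, and write $A=A(E)$.

If $A=2$, then $W$ has codimension two, and $X$ is smooth at its
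general point. The only divisor with this center and with log
discrepancy $2$ is the exceptional divisor of the blow-up of $W$.
Thus \eqref{NF} says that every $D\in\H$ has multiplicity larger than
$m$ along $W$. By \eqref{sing}, a general $\P^4$ cuts $X$ along a
smooth threefold, and it cuts $W$ along a curve. This contradicts
Proposition~\ref{pukhlikov}.

Hence $A\geq3$. Corollary~\ref{small}(ii) gives $\dim W\leq\sigma+2$,
and \eqref{largeA} gives $A\geq23$. Consider the subscheme
$\Sigma=\Sigma_{6/5}$. From \eqref{order} and \eqref{NF} we obtain
$$
\ord_E(\Sigma)\geq\Big\lfloor\frac{6(A-1)}5\Big\rfloor-A+1
=\Big\lfloor\frac{A-1}5\Big\rfloor=:e.
$$
We have $e\geq4$, so $\Sigma$ is not empty. Moreover $A\leq5e+5$, so
$A/e\leq25/4$. Corollary~\ref{upper}, applied at a point of $W$, gives
\begin{equation}\label{above}
\lc(\P^N,\Sigma)<1+\frac{\rho A}e\leq1+\frac{25}4\rho.
\end{equation}

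On the other hand, $\dim\Sigma\leq\sigma+2$ by
Corollary~\ref{small}(i). Proposition~\ref{regularity} shows that
$\Sigma$ is defined by forms of degree $\sigma+4$, and
Proposition~\ref{dfem} gives
\begin{equation}\label{below}
\lc(\P^N,\Sigma)\geq\frac{N-\sigma-2}{\sigma+4}>8\rho-1.
\end{equation}
Comparing \eqref{above} and \eqref{below}, we find $\rho<8/7$. This is
impossible, since $\rho\geq5/3$, and the theorem is proved.
\end{proof}

\end{document}
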